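# Multifractality of Critical Random Band Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N\times N$ real symmetric Gaussian band matrices with variances proportional to $(W^2+|x-y|^2)^{-1}$, plus a diagonal Cauchy potential of any fixed strength. This decay is the critical point of the Anderson transition for power-law band matrices. For fixed large $W$ and $N\to\infty$, we prove that the eigenvectors are multifractal. For every $q>0$, the mean of $\sum_x|u(x)|^{2q}$ scales as $N^{-(q-1)(1-\gamma q)+o(1/W)}$, with an explicit $\gamma\sim1/W$. This is the parabolic law predicted by Mirlin, Fyodorov, Dittes, Quezada and Seligman, including its constant. On $\mathbb Z$, the spectrum in any fixed energy window is purely singular continuous for large $W$, with local dimension $1-\gamma+o(1/W)$. The proof combines the characteristic flow with a priori estimates that hold conditionally on the disorder at all smaller scales.

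*Keywords and phrases:* Anderson transition, multifractality, power-law band matrices, characteristic flow.

## 1 Introduction

### 1.1 General background

The phases of a disordered quantum system can be distinguished by the moments of a normalized eigenvector,
$$\sum_x|u(x)|^{2q}\approx N^{-(q-1)D_q}.$$
Delocalized eigenvectors have $D_q=1$, and exponentially localized ones have $D_q=0$. At the Anderson transition a third behavior, *multifractality*, has been predicted since the work of Wegner [16]. There $D_q$ depends nontrivially on $q$, so no single length or dimension describes the eigenvector.

The standard model of this critical behavior is the power-law random band matrix [4, 10, 12], with variances decaying like $|x-y|^{-1-\alpha}$ on the line. The transition is predicted at $\alpha=1$, where every bandwidth $W$ gives a different critical point.

### 1.2 Informal description of the main results

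We determine the multifractal exponents at $\alpha=1$ to leading order in $1/W$:
$$D_q=1-\gamma q+o(1/W),\qquad \gamma=\frac1{2\pi W(\operatorname{Im}m)^2}.$$
Here $\operatorname{Im}m/\pi$ is the density of states. The bandwidth stays fixed as $N\to\infty$.

The result has three limitations. The proof needs real symmetry and a diagonal Cauchy potential, although the strength of this potential may be arbitrarily small. We treat averaged moments. We bound the upper and lower limits of the exponents without showing that they coincide.

### 1.3 Informal description of the main methods

Let $\rho=\operatorname{Im}G_{00}(E+i\eta)$. Since $\rho$ is harmonic, the growth of $\mathbb E\rho^q$ as $\eta$ decreases is determined by the mean of $|\eta(G^2)_{00}/\rho|^2$ under the law tilted by $\rho^q$. This is the half-plane form of Hardy's identity for integral means.

The tilted law is concentrated on events of polynomially small probability in $N$. Moreover, at fixed $W$, a local law fails with positive probability at each of the $\log N$ scales. We therefore prove the local law and a transport bound *conditionally* on the disorder near the origin, using the Cauchy variables. A multiscale argument then shows that the tilt is essentially determined by this inner disorder.

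The remaining Gaussian entries are added in order of increasing range along a characteristic flow. The constant $\gamma$ comes from the quadratic variation of this flow.

### 1.4 History and related results

For short-range band matrices on the line, Yau and Yin [17] and Erdős and Riabov [3] proved delocalization for $W\gg\sqrt N$. Drogin [2] proved localization for $W\ll\sqrt N$. For the Anderson model, the preprints [13, 14] establish extended states in $d\ge3$ and pure point spectrum in $d=2$. These works concern the two phases.

The closest rigorous work is by Fan, Yang and Yin [5]. They bound the localization length of power-law band matrices from below, by every power of $W$ when $\alpha=1$. Non-ergodic eigenvectors with a single fractal dimension are known in the mean-field Rosenzweig–Porter model [15]. The formula for $D_q$ was derived non-rigorously in [12] from a supersymmetric sigma model. We know of no earlier proof of multifractality for critical band matrices.

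We borrow several tools. The characteristic flow is used as in [3, 15, 17], and the mean resolvent formula is due to Lloyd [11]. The scattering formalism and the energy inequality in Lemma 4.2(ii) appear in [14]. So does the fractional moment bound (7.2), which goes back to [1]. We include their short proofs.

### 1.5 Notations and conventions

Constants in $\lesssim$ and $\sim$ may depend on the parameters $\lambda,E_0,q$ below. We take $W$ large, and then $N\ge N_0(W)$. Functions are identified with multiplication operators. We write $\|f\|_w^2=\sum_xw_x|f_x|^2$, and $\odot$ denotes the entrywise product.

Given a large parameter $X$, an event is *negligible* if its probability is $O_D(X^{-D})$ for every $D$. We write $Z\prec Z'$ if $\{Z>X^\epsilon Z'\}$ is negligible for every $\epsilon>0$.

## 2 Definition of the model

**Definition 2.1 (Critical band matrix).** Let $S(x)=A/(W^2+x^2)$, where $A=(1+o(1))W/\pi$ is chosen so that $\sum_{x\in\mathbb Z}S(x)=1$. On $\mathbb Z/N\mathbb Z$, set $S_{xy}=\sum_jS(x-y+jN)$ and
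$$H=Y+V.$$
Here $Y$ is real symmetric, with independent centered Gaussian entries of variance $(1+\delta_{xy})S_{xy}$. The independent diagonal matrix $V$ has i.i.d. entries with density $\lambda/(\pi(v^2+\lambda^2))$, where $\lambda>0$.

The operator on $\ell^2(\mathbb Z)$ is defined in the same way from $S(x-y)$. It is almost surely essentially self-adjoint on finitely supported vectors, because piecewise linear cutoffs $f_n$ on scale $2^n$ satisfy $\|[H,f_n]\|\to0$.

With $m_{sc}$ the Stieltjes transform of the semicircle law, define
$$\gamma(E):=\frac1{2\pi W\,(\operatorname{Im}m_{sc}(E+i\lambda))^2}.$$

## 3 Main results

Fix $\lambda,E_0,q,\epsilon>0$. The following statements hold for $W\ge W_0(\lambda,E_0,q,\epsilon)$ and $|E|\le E_0$.

**Theorem 3.1 (Multifractality of Eigenvectors).** Let $(E_j,u_j)$ be the normalized eigenpairs of $H$, and let
$$\mathcal I_q:=\frac1N\,\mathbb E\sum_{|E_j-E|\le1/W}\ \sum_x|u_j(x)|^{2q}.$$
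Then
$$\limsup_{N\to\infty}\Big|\frac{\log\mathcal I_q}{\log N}+(q-1)\big(1-\gamma(E)q\big)\Big|\le\frac\epsilon W.$$

At $E=0$, letting $\lambda\to0$ in the formula gives $D_q=1-q/(2\pi W)$, the prediction of [4, 12].

**Theorem 3.2 (Moments of the Local Density of States).** Let $G(z)=(H-z)^{-1}$, and let $J\subset[E-2/W,E+2/W]$ be an interval of length at least $1/W$. For
$$N^{-1}\log N\le\eta\le e^{-\sqrt{\log N}},\tag{3.1}$$
we have
$$\Big|\log\int_J\mathbb E\big(\operatorname{Im}G_{00}(E'+i\eta)\big)^q\,dE'-\gamma(E)q(q-1)\log\frac1\eta\Big|\le\frac\epsilon W\log\frac1\eta+C\sqrt{\log N}.$$

**Corollary 3.3 (Singular Continuous Spectrum).** Let $\nu_x$ be the spectral measure of $e_x$ for the operator on $\mathbb Z$. Almost surely, for every $x$ and $\nu_x$-almost every $E\in[-E_0,E_0]$,
$$\limsup_{\eta\to0}\Big|\frac{\log\nu_x([E-\eta,E+\eta])}{\log\eta}-1+\gamma(E)\Big|\le\frac\epsilon W.$$
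In particular, for large $W$ the spectrum in $[-E_0,E_0]$ is purely singular continuous.

## 4 The tilted measure strategy

### 4.1 Proof of the main results

Define
$$\rho=\operatorname{Im}G_{00}(E+i\eta),\qquad \xi=\frac{\eta\,(G^2)_{00}}\rho,\qquad d\mathbb P_q=\frac{\rho^q}{\mathbb E\rho^q}\,d\mathbb P.$$
The Ward identity gives $|\xi|\le1$ and $\eta/\|(H-E-i\eta)e_0\|^2\le\rho\le1/\eta$. In particular, $\mathbb E\rho^q\gtrsim\eta^q$.

**Proposition 4.1 (Tilted Variance).** Uniformly in $|E|\le E_0+1$ and in $\eta$ satisfying (3.1),
$$\mathbb E_q|\xi|^2=\gamma(E)+o(1/W).$$

We prove Proposition 4.1 in Section 6.

*Proof of Theorem 3.2.* It suffices to treat $F(\eta)=\int\theta\,\mathbb E\rho^q\,dE'$, where $\theta$ is a high power $\theta_0^K$ of a smooth bump supported within $3/W$ of $E$. Harmonicity gives $\eta^2\Delta\rho^q=q(q-1)\rho^q|\xi|^2$. Since $|\theta''|\le C_W(\theta/\eta+\eta^{K/2-1})$, Proposition 4.1 yields
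$$\eta^2F''=b(\eta)F,\qquad b(\eta)=q(q-1)\gamma(E)+o(1/W).$$

Put $u=\log(1/\eta)$ and $y=\partial_u\log F$. Then $|y|\le q$ and $\partial_uy=b-y-y^2$. At $u=\sqrt{\log N}$ we have $|\log F|\lesssim\sqrt{\log N}$.

If $q<1$, then $y\ge-q>-1$ throughout. If $q\ge1$, then $F\ge c_W$ by Jensen's inequality and Lemma 4.2(i) below, so $y$ exceeds $-1/2$ within time $O(\sqrt{\log N})$. In both cases $y$ is then attracted to the stable root near zero. After a further time $O_W(1)$, it stays within $o(1/W)$ of $q(q-1)\gamma(E)$. Integration in $u$ concludes the proof. ∎

*Proof of Theorem 3.1.* By translation invariance, $\mathcal I_q=\mathbb E\sum_jw_j^q$ with $w_j=|u_j(0)|^2$ and the same restriction on $E_j$. Take $\eta=N^{-1}\log N$. By Lemma 4.2(iii), every relevant interval of length $6\eta$ contains at most $N^{o(1)}$ eigenvalues, outside an event of probability $O(N^{-D})$.

The upper bound follows because $w_j\le2\eta\rho(E'+i\eta)$ for $|E'-E_j|\le\eta$. For the lower bound, on $\{|\xi|\le1/2\}$ we have
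$$\frac\rho2\le\rho-\eta\partial_\eta\rho=\sum_j\frac{2\eta^3w_j}{((E_j-E')^2+\eta^2)^2}.$$
The terms with $|E_j-E'|>3\eta$ contribute at most $\rho/5$. Hence $\eta\rho\lesssim\sum_{|E_j-E'|\le3\eta}w_j$ on this event, which has $\mathbb P_q$-probability $1-O(1/W)$.

Thus $\mathcal I_q$ is bounded above and below by $N^{1-q+o(1)}\int_J\mathbb E\rho^q$, for two suitable intervals $J$. Theorem 3.2 concludes the proof. ∎

*Proof of Corollary 3.3.* Couple the line and the ring on $[-N/4,N/4]$, and let $f$ be a piecewise linear cutoff supported in $[-N/8,N/8]$. The Gaussian matrix $H^{\mathbb Z}f-fH$ has row and column variances $O(W/N)$. The two values of $G_{00}$ therefore differ by $O_W(\eta^{-2}N^{-1/3})$ in every $L^p$.

Take $N=\lceil\eta^{-C}\rceil$ with $C$ large. Theorem 3.2 and the Borel–Cantelli lemma give, almost surely for all small dyadic $\eta$,
$$\sum_I\nu_0(3I)^q\le\eta^{(q-1)(1-\gamma q)-o(1/W)}.$$
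Here $I$ runs over the dyadic intervals of length $\eta$ near $E$, and $3I$ is the tripled interval. Markov's inequality, with one $q$ slightly above $1$ and one slightly below, gives the two dimension bounds. Translation invariance covers all $x$. ∎

### 4.2 Setup and notations

**Ordering the noise by range.** Let $\chi_R$ be the average over $R$ consecutive sites. Then $\varphi_R=\chi_R^*\chi_R$ has kernel $(R-|x|)_+/R^2$. For $R\ge10W$, put
$$a_R=R^2\big(S(R+1)-2S(R)+S(R-1)\big)\sim W/R^2.$$
The sum $\sum_{R'>R}a_{R'}\varphi_{R'}(x)$ equals $S(x)$ for $|x|\ge R$. For $|x|<R$, it lies between $0$ and $\min\{S(x),3A/R^2\}$.

Let $R_s\sim W/s$ be the decreasing step function that spends time $a_R$ at the value $R$ and diverges as $s\downarrow0$. Write $\chi_s,\varphi_s$ for the corresponding periodized operators. We realize $Y=Y_0$ as the endpoint of a Gaussian process $Y_s$ with variance profile $S-\int_0^s\varphi_u\,du$ and independent increments as $s$ *decreases*. The matrix $Y_s$ has range at most $R_s$.

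**Partially revealed potentials.** Let $\Lambda_r=[-r,r]$ for $r\le N/10$. We also allow the empty box, and the whole ring ($r=\infty$). Define
$$G(s,r,z)=\big(Y_s+V1_{\Lambda_r}-i\lambda1_{\Lambda_r^c}-z\big)^{-1},\qquad\Gamma=\operatorname{Im}z+\lambda1_{\Lambda_r^c}.$$
Then $\operatorname{Im}G=G\Gamma G^*$ and $\|\Gamma^{1/2}G\Gamma^{1/2}\|\le1$. With the same arguments $(s,r,z)$, set
$$\psi=Ge_0,\qquad\rho=\|\psi\|_\Gamma^2,\qquad\vartheta=\lambda\|1_{\Lambda_r^c}\psi\|^2,\qquad\mathcal E(f)=\|\Gamma^{1/2}[f,G]\Gamma^{1/2}\|_{\rm HS}^2.$$
We allow $z$ to depend on the site, provided its imaginary parts are comparable. In statements about $G(s,r,z)$, the letter $\eta$ denotes their size. We use Harnack's inequality in $z$ freely.

Put $m=\mathbb E(Y-E-i\lambda)^{-1}_{00}$ and $\varrho=\operatorname{Im}m$. Gaussian integration by parts and the Poincaré inequality give $m=m_{sc}(E+i\lambda)+o(1)$.

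All lengths $R_s,r,1/\eta$ below exceed $e^{\sqrt{\log N}/3}$. We discard events of probability $O_D(N^{-D})$ without comment, also under integrals in $s$. This is harmless because all integrands and tilts are polynomially bounded in $N$. Likewise, a factor $W^C$ in the upper limit of (3.1) changes nothing.

**The error parameter.** For an interval $I$, let $\mu_I=|I|^{-1}\sum_{x\in I}(G_{xx}-m)$. With $R=R_s$, define
$$\varepsilon=\max_y\Big(\frac1R\sum_{I\ni y,\,|I|=R}|\mu_I|^2\Big)^{1/2}+\max_I\frac{|I|\,|\operatorname{Im}\mu_I|}{|I|+W/\eta}+\frac1W.$$

**The flow.** Fix the potential, and let
$$z_s=z+ms,\qquad\eta_s=\operatorname{Im}z_s,\qquad d\tau=|ds|/\eta_s.$$
Itô's formula for $G(s,r,z_s)$ reads
$$dG=-G\,dY\,G+G\mathcal MG\,|ds|,\qquad\mathcal M=\frac1{R_s}\sum_{|I|=R_s}\mu_I1_I+\varphi_s\odot G.$$
The matrix $\varphi_s$ is positive semidefinite, with diagonal $\varphi_s(0)\lesssim\eta_s/W$. Schur's inequality gives $\|\varphi_s\odot G\|\lesssim1/W$, and so $\|\mathcal M\|\lesssim\varepsilon$. Consequently,
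$$\frac{dG_{00}}\rho=d\mathcal N+O(\varepsilon)\,d\tau,\qquad d[\mathcal N,\overline{\mathcal N}]=\frac2{\rho^2}\big\langle|\psi|^2,\varphi_s|\psi|^2\big\rangle|ds|\lesssim\frac{d\tau}W,\tag{4.1}$$
where $\mathcal N$ is a martingale. If $z$ is instead held fixed and $\eta R_s\ge W$, then (4.1) holds with $1+\varepsilon$ in place of $\varepsilon$.

### 4.3 A priori estimates

Let $\mathcal V_{r'}$ be generated by the entire process $(Y_s)$ and the potential in $\Lambda_{r'}$. The next three lemmas hold conditionally on $\mathcal V_{r'}$, for $r'\le r$. A bar indicates that $r$ is replaced by $r'$. We prove the lemmas in Section 7.

**Lemma 4.2 (Cauchy Averaging).**

(i) $\mathbb EG=\bar G$.

(ii) Suppose that $f$ is supported in an interval of length $\ell\ge R_s$, and is constant within distance $R_s$ of $\Lambda_{r'}$. Then $\mathbb E\,\mathcal E(f)\lesssim WR_s\,\ell\,\operatorname{Lip}(f)^2$.

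(iii) For every interval $I$ and every $p<\infty$,
$$\Big\|\eta\sum_{x\in I}(G-\bar G)_{xx}\Big\|_{L^p}\lesssim_p\Big(1+\eta\sum_{x\in I}\operatorname{Im}\bar G_{xx}\Big)^{1/2}.$$

(iv) $\mathbb E|G_{00}-\bar G_{00}|^{1/2}\lesssim\bar\vartheta^{1/2}$ and $\mathbb E\|\psi-\bar\psi\|_\Gamma^2\le\bar\vartheta$.

**Lemma 4.3 (Barrier Estimate).** Suppose that $X\ge W^{100}$, $\eta R_s\ge1$, $2r'\le r\le N/10$ and $r\ge X^{1/2}R_s/4$. Outside a negligible event,
$$\vartheta\le e^{-(\log X)^{5/2}}\bar\rho.$$

The local law depends on the inner box through a single quantity. Define
$$\Sigma(b)=\sum_{x=-r}^bG_{xx}(s,r,E+i/r),\qquad \mathsf D(s,r)^2=\frac{|\Sigma(r)|^2}{r^2}+\frac1{r^3}\sum_{|b|\le r}|\Sigma(b)|^2.$$
Let $\hat s(r)\sim W/r$ be a time at which $R_s=10^3r$.

**Lemma 4.4 (Conditional Local Law).** Suppose that $s\le\hat s(r')$, $|z-E|\le1/r'$, $\eta R_s\gtrsim W$ and $\eta\min\{r,N\}\le X^C$. Put $\mathsf d=r'\eta(1+\mathsf D(s,r'))$. Then
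$$\varepsilon\prec1+\mathsf d,\qquad\text{and}\qquad\varepsilon\prec\frac{1+\mathsf d}{\sqrt W}\quad\text{if }WR_s\le r\le N/10.$$
Moreover, for $s\le\hat s(r)$,
$$\mathsf D(s,r)\prec1+\frac{r'}r\,\mathsf D(s,r').$$
These bounds hold in every conditional $L^p$ norm, up to a factor $X^{o(1)}$, so they can be integrated in $s$. For an empty inner box they hold with $r'=\mathsf d=0$, provided $z\to E$ as $N\to\infty$.

## 5 Decoupling the tilt

Fix $E$, $\eta$, and the corresponding tilt $\mathbb P_q$. Let $r(X,\eta')$ be the power of two nearest to $X/\eta'$, and let $s(X,\eta')$ be a time with $R_s=\lceil X^{1/2}/\eta'\rceil$. Define
$$X_0=W^{100},\qquad\eta^{(0)}=X_0^{10}\eta,\qquad X_{j+1}=X_j^2,\qquad\eta^{(j+1)}=X_j^3\eta^{(j)}.$$
Let $j_*$ be the last index with $\eta^{(j)}\le\sqrt\eta$, so that $1/\eta\le X_{j_*}^C$. Set
$$r_j=r(X_j,\eta^{(j)}),\qquad s_j=s(X_j,\eta^{(j)}),\qquad\rho_j=\rho(s_j,r_j,E+i\eta^{(j)}).$$
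Note that $r_{j+1}\eta^{(j)}\sim1/X_j$. Let $\mathcal G_j$ be generated by the potential in $\Lambda_{r_j}$ and by $(Y_s)_{s\ge s_j}$. These $\sigma$-fields decrease in $j$, and $\rho_j$ is $\mathcal G_j$-measurable.

Let $\mathcal P(X,\eta')$ consist of the pair $(0,\infty)$ and all pairs $(s,r)$ with $s\le s(X,\eta')$ and $r\le N/10$ a power of two between $r(X,\eta')$ and $X^{20}r(X,\eta')$. Let $\Omega_j$ be the event that
$$\frac12\le\frac{\rho(s,r,E+i\eta^{(j)})}{\rho_j}\le2\quad\text{on }\mathcal P(X_j,\eta^{(j)}),\qquad\frac1{\hat s(r_j)}\int_0^{\hat s(r_j)}\mathsf D(s,r_j)^4\,ds\le X_j.\tag{5.1}$$
Consider any path of spectral parameters with $\eta_s\le2\eta^{(j)}$, and take $r'=r_{j+1}$ in Lemma 4.4. On $\Omega_{j+1}$, the second condition in (5.1) gives
$$\int\mathsf d^4\,d\tau\lesssim(r_{j+1}\eta^{(j)})^3\,WX_{j+1}\lesssim W/X_j.\tag{5.2}$$

**Lemma 5.1 (One Step).** Let $X=X_j$. Suppose that $\eta'=\eta^{(j)}$, or that $j=0$ and $\eta'=\eta$. Fix $z$ with $|z-E-i\eta'|\le\eta'/2$, and put $s^\circ=s(X,\eta')$, $r^\circ=r(X,\eta')$. On $\Omega_{j+1}$, outside an event that is negligible conditionally on $\mathcal G_{j+1}$, we have
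$$\vartheta(s^\circ,r^\circ,z)\le e^{-(\log X)^2}\rho(s^\circ,r^\circ,z),\tag{5.3}$$
$$|G_{00}(s,r,z)-G_{00}(s^\circ,r^\circ,z)|\le X^{-1/5}\rho(s^\circ,r^\circ,z)\quad\text{on }\mathcal P(X,\eta'),\tag{5.4}$$
and $\Omega_j$ holds.

*Proof.* By (5.1) at level $j+1$ and Harnack's inequality,
$$\rho(s^\circ,r_{j+1},z)\le X^C\rho(s^\circ,r^\circ,z).$$
Lemma 4.3 now gives (5.3).

Next, let $r\le X^{20}r^\circ$. By (5.3) and Lemma 4.2(iv), enlarging the box from $r^\circ$ to $r$ changes $G_{00}$ by at most $\rho/X$. We then add the remaining noise with $z$ fixed. This takes $\tau$-time $s^\circ/\eta'\lesssim WX^{-1/2}\le X^{-0.49}$. By (4.1), (5.2) and Lemma 4.4, the change of $G_{00}$ is $\prec X^{-1/4}\rho$, uniformly in $s$. This proves (5.4) for finite $r$.

In particular, at time $s(X^2,\eta')$, the values of $\rho$ in the boxes $r^\circ$ and $r(X^2,\eta')$ are comparable. Lemma 4.3 therefore gives (5.3) with $X^2$ in place of $X$. We repeat the argument with $X^2,X^4,\dots$. Once the next box would exceed $N/10$, we enlarge directly to the whole ring. The errors and the failure probabilities are summable, which proves (5.4) for $(0,\infty)$.

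Finally, by the last bound in Lemma 4.4, the average of $\mathsf D^4$ in (5.1) is $\prec1+X_{j+1}(r_{j+1}/r_j)^3\lesssim1$. ∎

At level $j_*$, the same proof works with an empty inner box. The only change is the first comparison. It follows from $\bar\rho\le1/\lambda$ and $\rho\ge\eta'/\|G^{-1}e_0\|^2$, with $e^{(\log X)^2}$ in place of $X^C$. Hence $\Omega_{j_*}^c$ is negligible under $\mathbb P$, with parameter $X_{j_*}$.

Let $\widetilde{\mathbb P}_j$ be the law that agrees with $\mathbb P_q$ on $\mathcal G_j$, and under which all other variables are independent with their original distribution. Write $\widetilde{\mathbb P}=\widetilde{\mathbb P}_1$.

**Proposition 5.2 (Decoupling).** With parameter $X_0$, the laws $\mathbb P_q$ and $\widetilde{\mathbb P}$ have the same negligible events, and $\Omega_1^c$ is negligible.

*Proof.* Fix a large $D$, and define
$$\mathcal A_j=\{\mathbb P(\Omega_j^c\mid\mathcal G_j)\le X_j^{-D}\},\qquad p_j=\mathbb P_q\big((\Omega_j\cap\mathcal A_j)^c\big).$$
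On $\Omega_j$, Harnack's inequality gives $X_j^{-C}\le\rho/\rho_j\le X_j^C$. Therefore, on $\Omega_j\cap\mathcal A_j$,
$$\frac{d\mathbb P_q}{d\widetilde{\mathbb P}_j}=\frac{\rho^q}{\mathbb E[\rho^q\mid\mathcal G_j]}\le X_j^C,\tag{5.5}$$
where $C$ does not depend on $D$.

On $\mathcal A_{j+1}$, Lemma 5.1 gives $\mathbb P(\Omega_j^c\mid\mathcal G_{j+1})\lesssim_DX_j^{-2D}$. By Markov's inequality, $\mathbb P(\mathcal A_j^c\mid\mathcal G_{j+1})\lesssim_DX_j^{-D}$. Applying (5.5) at level $j+1$, we obtain
$$p_j\le p_{j+1}+C_DX_j^{C-D}.$$
Since $d\mathbb P_q/d\mathbb P\lesssim\eta^{-2q}$, we also have $p_{j_*}\lesssim_DX_{j_*}^{-D}$. Thus $p_1\lesssim_DX_1^{C-D}$.

By (5.5), every $\widetilde{\mathbb P}$-negligible event is therefore $\mathbb P_q$-negligible. For the converse, the event $\{\mathbb P_q(\Omega_1\mid\mathcal G_1)<1/2\}$ is negligible under both laws. Outside it, $\mathbb E[\rho^q\mid\mathcal G_1]\le X_1^C\rho_1^q$, so the density in (5.5) is at least $X_1^{-C}$ on $\Omega_1$. Finally, $\widetilde{\mathbb P}(\Omega_1^c)\le p_1+X_1^{-D}$. ∎

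## 6 The quadratic variation: Proof of Proposition 4.1

Throughout this section, $X=X_0$ and $r=r(X,\eta)$. Unless stated otherwise, we work under $\widetilde{\mathbb P}$ and use the lemmas of Section 4.3 with $r'=r_1$. For $z$ in the disc
$$\mathbb D=\{|z-E-i\eta|\le\eta/2\},$$
we run the flow $G(s,r,z_s)$ from $s_0$ down to $0$. By (5.4), its endpoint approximates the full $G_{00}(z)$ up to $O(W^{-20}\rho)$.

Let $s_\sharp$ be a time with $R_s\sim X^4/\eta^{(0)}$. Then
$$X^5\eta\lesssim s_\sharp\lesssim X^{-3}s_0.$$

### 6.1 Preliminary bounds

The total $\tau$-time is $O(\log W)$, and the times with $WR_s>r$ have $\tau$-measure $O(W^2/X)$. Lemma 4.4 and (5.2) therefore give
$$\int_0^{s_0}\varepsilon^4\,d\tau\prec W^{-2}.\tag{6.1}$$
By (4.1), the change of $G_{00}$ along the flow is $\prec W^{-1/2}\rho$. Its initial value is nearly constant for $z\in\mathbb D$. Cauchy's formula, together with a grid and continuity in $z$, yields
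$$|\xi|\prec W^{-1/2}.\tag{6.2}$$
Similarly, fix $s\le s_\sharp$ and an interval $I$, and run the flow down to $s$ with $z$ replaced by $z+\zeta\eta_s1_I$, where $|\zeta|=1/2$. Cauchy's formula in $\zeta$ gives
$$\eta_s|(G1_IG)_{00}|\prec W^{-1/2}\rho.\tag{6.3}$$

The argument for (6.2) applies at every height $\eta'\in[\eta,\eta^{(1)}]$. The corresponding tilts have mutual densities at most $X^C$. By Proposition 5.2, (6.2) thus holds at all these heights, under both $\mathbb P_q$ and $\widetilde{\mathbb P}$. Integrating in $\log\eta'$ gives $|\rho/\rho_1-1|\prec W^{-1/2}$.

The density (5.5) equals $(\rho/\rho_1)^q$ times a $\mathcal G_1$-measurable factor, and it has conditional mean one. Hence
$$\|\mathbb P_q-\widetilde{\mathbb P}\|_{\rm TV}\lesssim W^{-1/4}.\tag{6.4}$$

### 6.2 The spatial profile

Define
$$\sigma_s=\eta_s/\varrho,\qquad\Psi_s=\int_s^{s_0}(1-\varphi_u)\,du,\qquad T_{xy}=|G_{xy}|^2.$$

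**Lemma 6.1 (Profile).** There is a $\delta>0$ with the following property. If $s\le s_\sharp$, $R:=R_s\le W^{1+\delta}/\eta$ and $|k|\le W^\delta/R$, then
$$\widetilde{\mathbb E}\Big|\frac\varrho\rho\sum_y|\psi_y|^2e^{iky}-\frac1{\sigma_s+\widehat\Psi_s(k)}\Big|+\widetilde{\mathbb E}\sum_{|y|>W^{2\delta}R}\frac{|\psi_y|^2}\rho\lesssim\frac{W^{-\delta}}{\sigma_s}.$$

*Proof.* Choose a small $\kappa$, then a much smaller $\delta$, and set $M=W^\kappa$. We stop the flow when the integral in (6.1) reaches $W^{-2+\delta}$. This affects only a negligible event.

Let $0\le\theta\le1$ be smooth and supported in $[-1,1]$, with $\theta(0)=1$. For $s\le u\le s_0$, put
$$f(y)=\theta\Big(\frac y{W^{2\delta}R}\Big)e^{iky},\qquad g_u=(\sigma_u+\Psi_u)f.$$
Then $dg_u=-\varphi_uf\,|du|$. Taylor expansion gives
$$\|\Psi_uf\|_\infty\lesssim\frac{W^{1+2\delta}R_u}{R^2},\qquad g_s=(\sigma_s+\widehat\Psi_s(k))f+O(W^{-\delta}\sigma_s).\tag{6.5}$$

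The vector $Tg$ is the diagonal of $GgG^*$. By Itô's formula,
$$d(Tg)=T\varphi_uTg\,|du|+T\,dg+dn,\tag{6.6}$$
where $dn$ is the diagonal of
$$\big(G\mathcal MGgG^*+GgG^*\mathcal M^*G^*+G(\varphi_u\odot(GgG^*)^{\mathfrak t})G^*\big)|du|-G\,dY\,GgG^*-GgG^*dY\,G^*.$$

The main claim is that, for each $u$,
$$\|\varphi_u(T_ug_u-f)\|_\infty\lesssim M^{-1/3}.\tag{6.7}$$
We prove it outside an event of probability $O(M^{-1/4})$, provided that $\varepsilon\le W^{-1/4}$ at time $u$, and also at time $Mu$ if $R_u>R/M$. We use the bound $\|\chi_u^*b\|_\infty\le R_u^{-1/2}\|b\|$ repeatedly.

**Step 1. Energy bound.** At a time $v\ge s$ with $\varepsilon\le W^{-1/4}$, set
$$w_x=\operatorname{Im}G_{xx}/\varrho,\qquad\Theta=\sigma_vT_v,\qquad L=w-\Theta.$$
The Ward identity gives $0\le L\le2w$ and $\langle f,Lf\rangle\lesssim\mathcal E(f)/\eta_v$.

Split off from $f$ the function $f_2$, equal to $f-f(0)$ times a cutoff on scale $4(R_v+r_1)$. Lemma 4.2(ii) applies to the remainder. For $f_2$ we use $\langle f_2,Lf_2\rangle\le2\|f_2\|_w^2$. By Markov's inequality, outside an event of probability $O(M^{-1/4})$,
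$$\langle f,Lf\rangle\lesssim M^{1/4}W^{4\delta}R_v^2/R.\tag{6.8}$$
If $\chi$ averages on a scale between $R_v$ and $R$, then the definition of $\varepsilon$ and summation by parts give
$$\|\chi Lf\|^2\lesssim\langle f,Lf\rangle,\qquad\|\chi((w-1)f)\|_\infty\lesssim W^{\delta-1/4}.\tag{6.9}$$

If $R_u\le R/M$, take $v=u$. Since $T_ug_u-f=(w-1)f-Lf+T_u\Psi_uf$, the estimates (6.5), (6.8) and (6.9) prove (6.7).

**Step 2. A corrected test function.** Suppose that $R_u>R/M$, and take $v=Mu$. Write
$$\Phi=\int_u^v\varphi_{u'}\,du'=BB^*,\qquad Ba=\int_u^v\chi_{u'}^*a(u')\,du'.$$
By the Schwarz inequality, $B^*wB\le(v-u)(1+CW^{-1/4})$. Since $\sigma_v=\sigma_u+v-u\le M\sigma_u$, we have
$$\sigma_v-B^*\Theta B\ge\tfrac12\sigma_u+B^*LB.$$
Define
$$a=(\sigma_v-B^*\Theta B)^{-1}B^*(\Theta f-f),\qquad\tilde f=f+Ba.$$
This choice ensures that
$$\sigma_v\tilde f-\Phi\Theta\tilde f=(\sigma_v-\Phi)f=g_u-\Psi_vf.\tag{6.10}$$
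Testing the equation for $a$ against $a$ and using (6.9), we find
$$\sigma_u\|a\|^2\lesssim\langle f,Lf\rangle+MW^{4\delta-1/2}R.$$
The Schur test gives $\|\chi_{u'}\Theta B\|\lesssim\sqrt{\sigma_v}$ for $u'\in[u,v]$. Since $R_v\sim R_u/M$, the bounds (6.8) and (6.9) imply
$$\|\chi_u(\Theta\tilde f-f)\|^2\lesssim M\langle f,Lf\rangle+M^2W^{4\delta-1/2}R\lesssim M^{-2/3}R_u.\tag{6.11}$$

**Step 3. Propagation from $v$ to $u$.** For $u'\in[u,v]$, set
$$\tilde g_{u'}=\sigma_v\tilde f-\Big(\int_{u'}^v\varphi\Big)\Theta\tilde f,\qquad e_{u'}=T_{u'}\tilde g_{u'}-\Theta\tilde f.$$
Then $e_v=0$, and (6.6) gives $de=T\varphi e\,|du'|+dn$.

Let $\|\cdot\|_*$ denote the norm weighted by the current $\operatorname{Im}G_{xx}$, so that $\|Gb\|_{\rm HS}\le\eta_{u'}^{-1/2}\|b\|_*$ for diagonal $b$. Writing $\tilde g_{u'}=(\sigma_v-\Phi)f+(\int_u^{u'}\varphi)\Theta\tilde f$, we see that
$$\|\tilde g_{u'}\|_*^2\lesssim(1+\varepsilon)M^C\eta_{u'}^2R.$$

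Let $\chi$ average on a scale at least $R_{u'}$. We test the drift terms of $dn$ against $\chi^*b$ and apply the Hilbert–Schmidt bound to both diagonal factors. This shows that the drift of $\chi n$ has norm at most
$$C(1+\varepsilon)^{1/2}\,\varepsilon\,\eta_{u'}^{-1}\|\tilde g\|_*\,d\tau.$$
The quadratic variation of $\chi n$, summed over coordinates, is at most
$$C\,\varphi_{u'}(0)\,R_{u'}^{-1}\|G\|^4\|G\tilde g\|_{\rm HS}^2\,|du'|\lesssim W^{-2}\eta_{u'}^{-2}\|\tilde g\|_*^2\,d\tau.$$
Thus $\widetilde{\mathbb E}\|\chi_{u'}n_{u'}\|^2\lesssim M^CW^{\delta-1}R$ for every $u'\in[u,v]$, where $n_v=0$.

The Schur test also gives $\|\chi T_{u'}\chi_{u'}^*\|\lesssim(1+\varepsilon)/\eta_{u'}$. Grönwall's inequality for $\|\chi_{u'}e_{u'}\|$ therefore costs only a factor $M^C$. With probability $1-O(W^{-1/4})$, we obtain
$$\|\chi_ue_u\|^2\lesssim M^CW^{-1/2}R.$$
For small $\kappa$, this proves (6.7) when combined with (6.5), (6.10) and (6.11).

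**Step 4. The initial profile.** Let $f_0$ be a piecewise linear function that vanishes on $\Lambda_{2r_0}$ and equals one beyond distance $X^3/\eta^{(0)}$. Let $\psi'=\psi(s_0,r,z')$ with $z'=E+i\eta^{(0)}$. By (5.3) and Lemma 4.2(iv), $\|f_0\psi'\|_\Gamma^2/\rho_0$ is smaller than every power of $X$.

At time $s_0$ we have $\psi=\psi'+(z_{s_0}-z')G\psi'$ and $\eta^{(0)}/\eta_{s_0}\lesssim X^{1/2}$. Commuting $f_0$ through $G$ gives
$$\|f_0\psi\|_\Gamma^2\lesssim\big(X^{3/2}\mathcal E(f_0)+X^{-1}\big)\rho.$$
By Lemma 4.2(ii), applied to $1-f_0$, the right-hand side is $O(\rho/W)$ with probability $1-O(1/W)$. On the support of $1-f_0$ we have $f=1+O(1/W)$. Consequently,
$$(Tg)_0=\frac\rho\varrho\big(1+O(1/W)\big)\quad\text{at time }s_0.$$

**Step 5. The row at the origin.** By (6.6),
$$d(Tg)_0=\big(T\varphi_u(Tg-f)\big)_0|du|+dn_0.$$
Since $\|g_u\|_\infty\lesssim W^{2\delta}\sigma_u$, the operator norm bounds used for (4.1) show that the integral of $dn_0$ is $\prec W^{2\delta-1/2}\rho$.

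The first term is at most $\rho\,d\tau$ times the left-hand side of (6.7), which is always $O((1+\varepsilon)W^{2\delta})$. By (6.1), the times at which the condition on $\varepsilon$ in (6.7) fails have $\tau$-measure $O(W^{\delta-1})$. Hence, with probability $1-O(M^{-1/10})$,
$$(T_sg_s)_0=\frac\rho\varrho\big(1+O(M^{-1/10})\big).$$

Now apply the second estimate in (6.5). For $k=0$, together with $\sigma_s\|\psi\|^2\le\rho/\varrho$, it shows that the cutoff $\theta$ removes only $O(W^{-\delta}\rho/\sigma_s)$ of $\|\psi\|^2$. This gives the tail bound, and allows us to remove the cutoff for general $k$. Both quantities in the lemma are deterministically $O(1/\sigma_s)$, so the bounds pass to expectations. ∎

### 6.3 Completing the proof

Let $G_\sharp$ and $\rho_\sharp$ be the values of $G_{00}$ and $\rho$ at time $s_\sharp$ for $z=E+i\eta$. Consider the analytic function
$$h(z)=\frac{G_{00}(0,\infty,z)-G_\sharp}{\rho_\sharp},\qquad z\in\mathbb D.$$
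By Section 6.1, $\sup_{\mathbb D}|h|\prec W^{-1/2}$ and $|\xi-\eta h'(E+i\eta)|\prec W^{-1}$.

**The drift is of lower order.** At the times covered by Lemma 6.1, put $\ell=W^{2\delta}R$ and write
$$(G\mathcal MG)_{00}=\frac1R\sum_{|I|=R}\mu_I\,(G1_{I\cap\Lambda_\ell}G)_{00}+O\Big(\varepsilon\sum_{|y|>\ell}|\psi_y|^2+\frac\rho{W\eta_s}\Big).$$
By the Schwarz inequality and (6.3), the first term is $\prec\varepsilon W^{2\delta-1/2}\rho/\eta_s$. Lemma 6.1 controls the tail of $\psi$.

The remaining times, with $R_s>W^{1+\delta}/\eta$, have $\tau$-measure $O(W^{-\delta})$. Using (6.1), we find a $c>0$ such that, for each $z$, with probability $1-O(W^{-c})$,
$$h(z)=\mathcal N_0-\mathcal N_{s_\sharp}+O(W^{-1/2-c}).$$

**The variance.** We have $0\le\widehat\varphi_s(k)\lesssim\min\{1,(kR_s)^{-2}\}$. Apply Plancherel's identity to (4.1) and insert Lemma 6.1. This gives
$$\widetilde{\mathbb E}|\mathcal N_0-\mathcal N_{s_\sharp}|^2=Q(\operatorname{Im}z)+O(W^{-1-c}),$$
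where, summing over the momenta of the ring,
$$Q(y)=\frac2{\varrho^2}\int_0^{s_\sharp}\frac1N\sum_k\frac{\widehat\varphi_s(k)}{(y/\varrho+s+\widehat\Psi_s(k))^2}\,ds.$$

Let $\Omega=\{\sup_{\mathbb D}|h|\le W^{-1/2+c/100}\}$, whose complement is negligible. The martingale has sub-Gaussian tails with variance $O(W^{-1}\log W)$. Hence
$$\widetilde{\mathbb E}\,1_\Omega|h(z)|^2=Q(\operatorname{Im}z)+O(W^{-1-c/2}).$$

Average this identity over the circle of radius $a=\eta W^{-c/8}$ around $E+i\eta$, and subtract its value at the center. On the left, the power series of $h$ yields $a^2|h'|^2+O((a/\eta)^4\sup_{\mathbb D}|h|^2)$. On the right, we obtain $(1+o(1))a^2Q''(\eta)/4$. We pass to $\mathbb P_q$ using (6.2), (6.4) and $|\xi|\le1$, and conclude that
$$\mathbb E_q|\xi|^2=\tfrac14(1+o(1))\,\eta^2Q''(\eta)+o(1/W).$$

**The constant.** The momenta $|k|>\eta$ contribute $O(W^{-2}\eta^{-2})$ to $Q''(\eta)$. For the others we integrate in $s$, using $\partial_s(s+\widehat\Psi_s)=\widehat\varphi_s$. The boundary term at $s_\sharp$ is of lower order. For these momenta,
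$$\widehat\Psi_0(k)=(1+o(1))\sum_xS(x)(1-\cos kx)=(1+o(1))\,\pi A|k|.$$
Since $N\eta\to\infty$, the sum over $k$ becomes an integral:
$$Q''(\eta)=\frac{4+o(1)}{\pi\varrho^4}\int_0^\infty\frac{dk}{(\eta/\varrho+\pi Ak)^3}=\frac{2+o(1)}{\pi^2A\varrho^2\eta^2}.$$
With $A=(1+o(1))W/\pi$, this concludes the proof of Proposition 4.1. ∎

## 7 Proof of the technical lemmas from Section 4

### 7.1 Bounds on the Gaussian part

We use four standard facts. For each fixed $s$, they fail with probability $O_D(N^{-D})$.

**(G1)** For every $x$, $\sum_y(Y_s)_{xy}^2|x-y|^2\lesssim WR_s$. This is concentration of weighted $\chi^2$ sums.

**(G2)** Restrict $Y_s-z-i\lambda$ to any set of sites. The block of its inverse between an interval and a set at distance $\ell$ from that interval has norm $O(R_s^{-\ell/(10R_s)})$.

To see this, conjugate by the corresponding exponential weight. The resulting change of $Y_s$ is Gaussian, with row variances $O(WR_s^{-3/4})$. Its norm is $o(1)$ by the bound for Gaussian matrix series, so the Combes–Thomas argument applies.

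**(G3)** Let $G^\lambda=(Y_s-z-i\lambda)^{-1}$. For every interval $I$,
$$\Big|\sum_{x\in I}(G^\lambda_{xx}-m)\Big|\le W^{-10}|I|+|I|^{1/2}\log N.$$
This follows from Gaussian concentration and $\|Y-Y_s\|\le\sqrt s\log N$.

**(G4)** If $s\le\hat s(r)$ and $|z-E|\le1/r$, then $\|Ge_x\|^2\lesssim r\operatorname{Im}G_{xx}$ for all $x\in\Lambda_r$, whatever the potential.

To prove (G4), let $J=(r,100r]$. The $J\times\Lambda_r$ block of $Y_s$ is the sum of an i.i.d. Gaussian matrix $Z$ with variance $cW/r^2$ and an independent matrix $Z'$. The columns indexed by $J$ of the exterior block $Y_{\rm out}$ have squared Hilbert–Schmidt norm $O(r)$. Hence there is a subspace of $\ell^2(J)$ of dimension at least $30r$ that is orthogonal to the range of $Z'$, and on which $Y_{\rm out}$ is bounded.

The projection $\Pi$ onto this subspace is independent of $Z$, so $\Pi Z$ has least singular value $\gtrsim r^{-1/2}$. Applying $\Pi$ to the equation for $Ge_x$ gives
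$$\|1_{\Lambda_r}Ge_x\|^2\lesssim r\|1_{\Lambda_r^c}Ge_x\|^2\lesssim r\operatorname{Im}G_{xx}.$$

### 7.2 Cauchy averaging: Proof of Lemma 4.2

Attach a *port* of strength $\operatorname{Im}z$ to each site, and a second port of strength $\lambda$ to each site whose potential is unrevealed. Let $K$ have one column $\sqrt{\text{strength}}\,e_x$ for each port, so that $KK^{\mathfrak t}=\Gamma$. By the Ward identity,
$$U=1+2iK^{\mathfrak t}GK$$
is symmetric and unitary. Put $P_{ab}=|U_{ab}|^2$ and $\nu_a=1-P_{aa}$.

Revealing $V_x$ removes the $\lambda$-port $a$ at $x$. The phase $\zeta_a=(V_x+i\lambda)/(V_x-i\lambda)$ is uniform on the circle. For a set $\mathcal C$ of removed ports, the Woodbury formula gives
$$G^{\rm new}=G+2i\,GK_{\mathcal C}(\zeta^{-1}-U_{\mathcal{CC}})^{-1}K_{\mathcal C}^{\mathfrak t}G.\tag{7.1}$$
For a single port this becomes $U_{bc}^{\rm new}=U_{bc}+\omega U_{ba}U_{ac}$, where $\omega=\zeta_a/(1-\zeta_aU_{aa})$. We have
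$$\mathbb E\omega=0,\qquad\mathbb E|\omega|^2=\frac1{\nu_a},\qquad|\omega|\le\frac2{\nu_a},\qquad\mathbb EP^{\rm new}_{bc}=P_{bc}+\frac{P_{ba}P_{ac}}{\nu_a}.$$

**Part (i).** This follows from $\mathbb E\omega=0$.

**Part (ii).** Give each port the value of $f$ at its site, so that $\sum_{b,c}P_{bc}|f_b-f_c|^2=4\mathcal E(f)$. Removing $a$ decreases this sum in expectation by
$$2\nu_a\Big|f_a-\nu_a^{-1}\sum_{b\ne a}P_{ab}f_b\Big|^2.$$
Thus $\mathbb E\,\mathcal E(f)\le\bar{\mathcal E}(f)$. The commutator $[f,Y_s]$ is supported outside $\Lambda_{r'}$, so $\bar{\mathcal E}(f)\le\lambda^{-2}\|[f,Y_s]\|^2_{\rm HS}$. Now use (G1).

**Part (iii).** Identify $I$ with its permanent ports, and let $p_a=\sum_{x\in I}P_{xa}$. Remove the other ports in question one at a time. The martingale $\eta\sum_{x\in I}G_{xx}$ has jumps $O(|\omega|p_a)=O(1)$, with conditional variances $O(p_a^2/\nu_a)$.

Let $Z$ be the sum of $p_a$ over the ports still to be removed. At each step, $Z$ decreases in conditional expectation by at least $p_a^2/\nu_a$. Moreover, $Z\lesssim\eta\sum_{x\in I}\operatorname{Im}G_{xx}$.

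Let $\Delta$ be the maximal deviation of the martingale. The Burkholder and Garsia–Neveu inequalities give, for $p\ge1$,
$$\|\Delta\|_{2p}\lesssim_p1+\|\sup Z\|_p^{1/2}\lesssim1+\Big(\eta\sum_{x\in I}\operatorname{Im}\bar G_{xx}+\|\Delta\|_{2p}\Big)^{1/2}.$$
This proves (iii).

**Part (iv).** For a unitary diagonal $\zeta$, the function $w\mapsto\langle b,(1-w\zeta U_{\mathcal{CC}})^{-1}b\rangle$ has nonnegative real part in the unit disc. Kolmogorov's inequality bounds its moment of order $1/2$ on the circle. Polarization, rotation invariance of the phases, and testing against a Gaussian vector then give
$$\mathbb E\|F(\zeta^{-1}-U_{\mathcal{CC}})^{-1}b\|^{1/2}\lesssim(\|F\|_{\rm HS}\|b\|)^{1/2}\tag{7.2}$$
for every matrix $F$. Together with (7.1), this proves the first bound. For the second, part (i) gives
$$\mathbb E\|\psi-\bar\psi\|_\Gamma^2=\bar\rho-\|\bar\psi\|_\Gamma^2\le\bar\vartheta.\qquad∎$$

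### 7.3 Barriers: Proof of Lemma 4.3

Take $n=\lfloor(\log X)^2\rfloor$ and equally spaced radii $r/2=b_0<\dots<b_n=r$, with spacing $\ell$. Then $\ell/R_s\ge X^{1/3}$ and $WR_s/\ell\le X^{-1/3}$. Write $\vartheta_{(i)},\rho_{(i)}$ for the values in the box $b_i$. Lemma 4.2(i) gives $\mathbb E\rho_{(i)}=\bar\rho$.

To pass from $b_i$ to $b_{i+1}$, first reveal the potential at $b_i+\ell/3<|x|\le b_{i+1}$. By (G2), the old $\psi$, truncated before this region, is an approximate solution of the new equation. Since $\|G\|\le1/\eta\le R_s$, the squared norm of the change in $\psi$ is at most $e^{-X^{1/4}}\rho_{(i)}$. The same bound holds for the squared norm of $\psi$ beyond $b_{i+1}$.

Let $F$ be the block of $U$ between the $\lambda$-ports of the remaining layer and those outside $b_{i+1}$. Apply Lemma 4.2(ii), whose proof allows any set of revealed sites, to a linear ramp across the region just revealed. This gives $\mathbb E\|F\|_{\rm HS}^2\lesssim X^{-1/3}$.

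Now reveal the remaining layer. By (7.1) and (7.2),
$$\mathbb E\,\vartheta_{(i+1)}^{1/4}\le CX^{-1/12}\,\mathbb E\,\vartheta_{(i)}^{1/4}+C\big(e^{-X^{1/4}}\bar\rho\big)^{1/4}.$$
After $n$ steps, $\mathbb E\vartheta^{1/4}\le e^{-c(\log X)^3}\bar\rho^{1/4}$. Markov's inequality concludes the proof. ∎

### 7.4 The local law: Proof of Lemma 4.4

We first estimate the conditional mean $\bar G$. Let $\bar G'=G(s,r',E+i/r')$. For $x\in\Lambda_{r'}$, the resolvent identity and (G4) give
$$|\bar G_{xx}-\bar G'_{xx}|\lesssim(\operatorname{Im}\bar G_{xx}\operatorname{Im}\bar G'_{xx})^{1/2},$$
and hence $|\bar G_{xx}-\bar G'_{xx}|\lesssim\operatorname{Im}\bar G'_{xx}$. The inner box therefore contributes $O(r'\mathsf D(s,r'))$ to $\sum_{x\in I}\bar G_{xx}$, in mean square over the endpoints of $I$. For the imaginary part, positivity gives this bound for every $I$.

Outside the inner box, $\bar G-G^\lambda$ has rank at most $2r'+1$ and norm at most $2/\lambda$. With (G3), we obtain in the same sense
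$$\eta\Big|\sum_{x\in I}(\bar G_{xx}-m)\Big|\lesssim1+\mathsf d+W^{-5}\eta|I|.$$
Lemma 4.2(iii) bounds the fluctuation $\eta\sum_{x\in I}(G-\bar G)_{xx}$ by $(1+\mathsf d+\eta|I|)^{1/2}$ in every $L^p$.

For the first term of $\varepsilon$, group the points $y\in\Lambda_{3r}$ into cells of length $R_s$. Apply Minkowski's inequality to the average over the intervals meeting each cell. For the second term, use intervals with endpoints on a grid of spacing $\sqrt W/\eta$, and interpolate by positivity.

There are at most $X^C$ cells and grid intervals, so a union bound gives $(1+\mathsf d)/\sqrt W$ in this region. Outside it, we always have $|G_{xx}|\le1/\lambda$. If $WR_s\le r$, then (G2) shows that $G_{xx}=G_{xx}^\lambda+O(R_s^{-1})$ outside $\Lambda_{2r}$, and (G3) applies. This proves both bounds on $\varepsilon$.

Finally, take $z=E+i/r$ and $I=[-r,b]$. The same estimates on the mean and the fluctuation give $\mathsf D(s,r)\prec1+(r'/r)\mathsf D(s,r')$. ∎
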